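\documentclass{amsart}
\usepackage{amssymb,amsmath}

\newcounter{punct}[section]
\renewcommand{\thepunct}{\thesection.\arabic{punct}}
\def\punct{\refstepcounter{punct}\thepunct. }
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\def\sm{\smallskip}
\def\E{\mathbb E}
\def\P{\mathbb P}
\def\N{\mathbb N}
\def\Z{\mathbb Z}
\def\R{\mathbb R}
\def\cC{\mathcal C}
\def\cE{\mathcal E}
\def\cH{\mathcal H}
\def\cS{\mathcal S}
\def\frz{\mathfrak z}
\def\wt{\widetilde}
\def\sgn{\operatorname{sgn}}
\def\num{\sum\nolimits^{\#}}
\def\kappa{\varkappa}
\def\epsilon{\varepsilon}
\def\le{\leqslant}
\def\ge{\geqslant}

\begin{document}

\begin{center}
\bf\Large Central polymorphisms, commutators,\\ and square-tiled surfaces
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
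\end{center}

\bigskip

{\small Central polymorphisms of the space of virtual permutations are given by Neretin's sums over dessins d'enfant. We show that in large genus the sum over connected dessins is close to a simple product. The estimate is pointwise and holds uniformly for all finite symmetric groups, so it can be summed along the diagonal. We obtain that an even permutation of $N$ points with a large support is the commutator of $(2+o(1))\,N!$ transitive pairs, whatever the relation between $N$ and the size of the support. This is an asymptotic formula for the number of surfaces tiled by $N$ squares in any stratum of Abelian differentials, uniform in $N$. We also find the joint law of the circumferences and heights of the cylinders of a random square-tiled surface in any non-hyperelliptic component. In particular, we prove the conjecture of Delecroix, Goujard, Zograf, and Zorich that the number of cylinders in an Abelian stratum behaves as the number of cycles of a uniform permutation, and we show that the areas of the cylinders have the Poisson--Dirichlet limit.}

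\section{Introduction. Polymorphisms, dessins, and square-tiled surfaces}

{\bf\punct Some notation.}
Let $I_n=\{1,\dots,n\}$, and let $[u]$ be the number of cycles of a permutation $u$. By $\Upsilon^N_n:S_N\to S_n$ we denote the canonical projection, which deletes the numbers $>n$ from the cycles.

Fix a list $\{k_j\}$ of integers $k_j\ge2$. Set $n=\sum k_j$ and choose $c\in S_n$ with cycles of lengths $k_j$. Let $\frz$ be the order of its centralizer in $S_n$. For $N\ge n$ we also regard $c$ as an element of $S_N$ and denote its conjugacy class by $\cC_N$, so
$$\#\cC_N=\frz^{-1}N(N-1)\cdots(N-n+1).$$

Throughout the paper $\delta=10^{-6}$; we make no attempt to optimize it. {\it The number $n$ is larger than an absolute constant, and all constants in $O(\cdot)$ are absolute.} In particular, they depend neither on $\{k_j\}$ nor on $N$.

\bigskip

{\bf\large A. Kernels}

\bigskip

{\bf\punct Central polymorphisms.}
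A typical virtual permutation \cite{KOV} is a collection of circles (tables) of total length 1 with a sequence of points on them. Neretin \cite{Ner} studied the closure of the bisymmetric group in the semigroup of polymorphisms of this space. A list $\{k_j\}$ determines a central element of the closure. It cuts the tables at $n$ independent uniform points and reglues the pieces according to $c$. The formula of \cite{Ner}, Sect.~3, gives the law of the new lengths as a sum over dessins d'enfant of convolutions of Dirichlet distributions.

This sum has factorially many terms, and their densities are only piecewise polynomial. Our first purpose is to evaluate it for large $n$. We do this for all finite symmetric groups at once.

\sm

{\bf\punct The local limit theorem.}
Let $\ell=(\ell_1,\dots,\ell_r)$ and $\ell'=(\ell'_1,\dots,\ell'_{r'})$ be lists of positive integers with the same sum $M\ge n$. Consider pairs $\sigma,\sigma'\in S_M$ with numbered cycles of lengths $\ell_i$ and $\ell'_j$, such that $\sigma'\sigma^{-1}\in\cC_M$ and the group $\langle\sigma,\sigma'\rangle$ is transitive. Denote by $H(\ell,\ell')$ their number divided by $M!$. This is a connected Hurwitz number with three branch points. It vanishes unless $r-r'\equiv n-[c]\pmod 2$.

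\begin{theorem}\label{th:kernel}
Let $r,r'\le n^\delta$ and $r-r'\equiv n-[c]\pmod2$. Set $q=1-n/M$. Then $H(\ell,\ell')=H^*(\ell,\ell')\bigl(1+O(n^{-\delta})\bigr)$, where
$$
H^*(\ell,\ell')=2\,\#\cC_M\cdot\frac Mn\,
\prod_{i=1}^r\frac{1-q^{\ell_i}}{\ell_i}\,\prod_{j=1}^{r'}\frac{1-q^{\ell'_j}}{\ell'_j}.
$$
\end{theorem}

Let $M\to\infty$. Multiplication by a random element of $\cC_M$ converges weakly to the cutting and regluing of tables, and uniform two-sided bounds pass to the limit. We get the following statement.

\begin{corollary}
Let $r,r'$ be as above. Take tables of lengths $x_1,\dots,x_r$, rescaled so that $\sum x_i=1$. In Neretin's formula keep the connected dessins that replace these tables by $r'$ tables, and list the new tables in random order. The resulting measure on the simplex $\sum x'_j=1$ has density
$$
\frac{2}{n\,r'!}\,\prod_i(1-e^{-nx_i})\,\prod_j\frac{1-e^{-nx'_j}}{x'_j}\,\bigl(1+O(n^{-\delta})\bigr)
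$$
with respect to $dx'_1\dots dx'_{r'-1}$.
\end{corollary}

Theorem \ref{th:kernel} says more than the corollary, since it also holds on the walls between the domains of polynomiality. The diagonal $\ell=\ell'$ lies in these walls.

\bigskip

{\bf\large B. Traces}

\bigskip

{\bf\punct Commutators.}
Multiplication by a random element of $\cC_N$ is a Markov operator on the set of cycle types. Its trace is the number of solutions of $\tau\sigma\tau^{-1}\sigma^{-1}=c$ divided by $N!$. For even $c$ the trace diverges as $N\to\infty$, because of intransitive pairs $(\sigma,\tau)$. Its connected part turns out to be almost constant.

\begin{theorem}\label{th:count}
Let $c$ be an even permutation moving $n$ points. For every $N\ge n$, the number of pairs $\sigma,\tau\in S_N$ that generate a transitive group and satisfy $\tau\sigma\tau^{-1}\sigma^{-1}=c$ is
$$2\,N!\,\bigl(1+O(n^{-\delta})\bigr).$$
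\end{theorem}

Such a pair defines a {\it square-tiled surface}: we glue $N$ unit squares by $\sigma$ horizontally and by $\tau$ vertically. The surface has genus $g$, where $2g-2=n-[c]$. It carries an Abelian differential with zeros of orders $k_j-1$, so it is a point of the stratum $\cH=\cH(\{k_j-1\})$, whose dimension is $n+1$. We count surfaces with weights $1/\#\mathrm{Aut}$. The theorem says that {\it the stratum contains $2\,\#\cC_N\,(1+O(n^{-\delta}))$ surfaces with $N$ squares, for each $N\ge n$.} For $N<n$ there are no such surfaces.

\sm

{\bf\punct Cylinders.\label{ss:model}}
The horizontal saddle connections cut a square-tiled surface into cylinders. Denote their circumferences by $\ell_i$ and their heights by $h_i$, so $\sum h_i\ell_i=N$. We compare the unordered list $\{(\ell_i,h_i)\}$ with the following {\it model}. Set $p=n/N$, $q=1-p$.

\sm

--- Take a uniform element of $S_n$. Let $r$ be its number of cycles, and let $a_2,\dots,a_r$ be the lengths of the cycles that do not contain 1, in random order.

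--- Independently for $i\ge2$, let $\ell_i$ be a sum of $a_i$ independent variables with the law $pq^{y-1}$, $y\ge1$. Then choose $h_i$ with the law $(1-q^{\ell_i})\,q^{(h-1)\ell_i}$, $h\ge1$.

--- Set $h_1=1$ and $\ell_1=N-\sum_{i\ge2}h_i\ell_i$.

\sm

Denote by $P_n(r)$ the probability that a uniform element of $S_n$ has $r$ cycles.

\begin{theorem}\label{th:cyl}
Let $N\ge n$. Consider a random surface with $N$ squares in $\cH$, or in any non-hyperelliptic connected component of $\cH$.

{\rm a)} For $r\le n^\delta$ it has $r$ cylinders with probability $P_n(r)\bigl(1+O(n^{-\delta})\bigr)$. For $r>n^\delta$ this probability is at most $n^{-\delta r/6}$.

{\rm b)} The law of the list $\{(\ell_i,h_i)\}$ is within $O(n^{-\delta})$ of the model in total variation.

{\rm c)} With probability $1-O(n^{-\delta})$ the union of the horizontal saddle connections is connected.

{\rm d)} If all $k_j$ are odd, then each of the two non-hyperelliptic components contains the fraction $1/2+O(n^{-\delta})$ of the surfaces with $N$ squares in $\cH$.
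\end{theorem}

We have $P_{n+1}(r)=P_n(r)(1+O(r/n))$ for $r\le n^\delta$, see Subsect.~\ref{ss:est-model}. So averaging a) over the number of squares and letting it tend to infinity, we obtain the conjecture of Delecroix, Goujard, Zograf, and Zorich on Abelian strata (\cite{DGZZ2}, Sect.~1 and Subsect.~6.2). Classical facts on uniform permutations give more.

\begin{corollary}
Let $n\to\infty$, with $N\ge n$ varying arbitrarily. The relative areas $h_i\ell_i/N$, in decreasing order, converge in law to the Poisson--Dirichlet distribution with parameter $1$. All heights are equal to $1$ with probability $1/(1+q)+o(1)$.
\end{corollary}

Indeed, in the model $\max_{i\ge2}|h_i\ell_i/N-a_i/n|\to0$ in probability. A cycle of length $a$ gives $h>1$ with probability $(q/(1+q))^a$, and the numbers of short cycles are asymptotically independent Poisson variables with means $1/a$.

\sm

{\bf\punct Earlier work.}
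Two ends of Theorem \ref{th:count} were known. If $c$ has few fixed points in $S_N$, the number of solutions follows from the Frobenius formula and character estimates, see Garion, Shalev \cite{GS} and Larsen, Shalev \cite{LaS}. If $c$ is fixed and we average over $N\to\infty$, we get the Masur--Veech volume of $\cH$, see Eskin, Okounkov \cite{EO} and Zorich \cite{Zor}. In this limit the theorem becomes the formula $\operatorname{Vol}\cH\sim4/\prod k_j$. It was conjectured by Eskin and Zorich \cite{EZ} and proved by Aggarwal \cite{Agg} and by Chen, M\"oller, Sauvaget, Zagier \cite{CMSZ}; the latter paper also treats the components. Their error terms are better than ours. We do not use these results, so we get another proof of this formula. For Hurwitz numbers in a different regime of large genus, see Louf, Teyssier \cite{LT}.

In the same limit $N\to\infty$, the case $r=1$ of Theorem \ref{th:cyl}.a for strata was obtained in \cite{DGZZ1}. Yakovlev \cite{Yak} found a generating function for the contributions of $r$-cylinder surfaces to the minimal stratum $\cH(2g-2)$. For the principal stratum of quadratic differentials, the number of cylinders and their areas were studied in \cite{DGZZ2} and by Delecroix, Liu \cite{DL}. These works rest on asymptotics of intersection numbers, and the limit laws there are different. On the difficulties caused by the walls, see \cite{Yak}, \cite{DGY}.

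We borrow several ideas. The counting of surfaces by metric ribbon graphs is from \cite{Zor}. The use of characters for face degrees of random maps is due to Gamburd \cite{Gam}, see also \cite{CP}. Edge-by-edge explorations of random maps were used by Budzinski, Curien, Petri \cite{BCP}. The relation between spin parity and projective characters was found by Eskin, Okounkov, Pandharipande \cite{EOP}, and Lemma \ref{l:arf} is a sign computation of Kasteleyn type, cf.\ \cite{CR}.

\sm

{\bf\punct The structure of the paper.}
If $N$ is much larger than $n$, character estimates in $S_N$ do not help, since intransitive pairs dominate. We descend to $S_n$ by the map $\Upsilon$. There characters control the degrees of faces (Section 2), and a local central limit theorem passes from degrees to perimeters (Section 3). In Section 4 we sum over the diagonal. The main difficulty there is to exclude surfaces with many cylinders. Section 5 deals with connected components.

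\section{Random metric dessins}

We set $\rho=n^\delta$ and $T=\rho^{100}=n^{0.0001}$. Notice that $n^{O(\rho)}=e^{o(T)}$. By $C$ and $\kappa$ we denote large and small positive absolute constants, which can change from line to line.

\sm

{\bf\punct Dessins.}
We regard $u\in S_n$ as a {\it dessin}. Its {\it edges} are the elements of $I_n$. Its {\it upper faces} are the cycles of $u$, its {\it lower faces} are the cycles of $cu$, and its {\it components} are the orbits of $\langle u,c\rangle$. The {\it degree} $a_f$ of a face $f$ is its number of edges. A {\it metric} is a vector $y\in\N^n$, where $\N=\{1,2,\dots\}$, and the {\it perimeter} of $f$ is $\sum_{x\in f}y_x$. A dessin is {\it numbered} if its upper faces are numbered by $1,\dots,r$ and its lower faces by $1,\dots,r'$. The symbol $\num$ denotes the sum over all numberings; it is empty if the numbers of faces are not $r,r'$.

Let $\sigma\in S_M$, and let $\langle\sigma,c\rangle$ be transitive. Then each cycle of $\sigma$ meets $I_n$. Set $u=\Upsilon^M_n\sigma$, and let $y_x$ be the time of the first return of $x$ to $I_n$. The permutation $c\sigma$ has the projection $cu$ and the same return times. Each pair $(u,y)$ comes from $(M-n)!$ permutations $\sigma$. Hence {\it $\frz\,H(\ell,\ell')$ is the number of connected numbered metric dessins with perimeters $\ell,\ell'$.}

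A linear relation between the perimeters has opposite coefficients at the two faces of any edge. So there is precisely one relation for each component. If there are $F$ faces and $m+1$ components, then the perimeters form a system of rank $F-1-m$.

\sm

{\bf\punct Geometric lengths.}
Let $0<p\le1$, $q=1-p$. Below $u$ is uniform in $S_n$, and the $y_x$ are independent of $u$ and of each other, with $\P(y_x=y)=pq^{y-1}$. Let $Y_a$ be a sum of $a$ such variables. Then
\begin{equation}\label{eq:w}
w(\ell):=\sum_{a\ge1}\frac{\P(Y_a=\ell)}a=\frac1\ell\sum_{a\ge1}\binom\ell a p^aq^{\ell-a}=\frac{1-q^\ell}\ell,
\qquad \frac p{1+p\ell}\le w(\ell)\le p.
\end{equation}
The variables $\xi_x=py_x-1\ge-1$ have mean 0 and variance $q$, and $\P(\xi_x>t)\le e^{-t}$. Since $p$ can be arbitrarily small, every estimate must retain the correct power of $p$.

\begin{lemma}\label{l:rank}
Let $\cS$ be a system of linear equations for $y$ of rank $k$. Then $\P(\cS)\le p^k$. If $|s_x|\le1/2$, then
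$$\E\bigl[e^{\sum s_x\xi_x};\,\cS\bigr]\le(Cp)^k\,e^{C\sum s_x^2}.$$
In particular, for any set $A$ of $a$ edges,
\begin{equation}\label{eq:bern}
\P\Bigl(\cS,\ \Bigl|\sum\nolimits_{x\in A}\xi_x\Bigr|\ge t\Bigr)\le2(Cp)^k\,e^{-\kappa\min(t,\,t^2/a)}.
\end{equation}
\end{lemma}

{\sc Proof.} Some $k$ variables are determined by the others. For them we use $pq^{y-1}\le p$ and $pq^{y-1}e^{s(py-1)}\le Cp$. For the others we use $\E e^{s\xi}\le e^{Cs^2}$. \hfill$\square$

\sm

{\bf\punct Degrees of faces.}
We need three known estimates for the irreducible characters $\chi$ of $S_k$. If $v$ has at most $k^\alpha$ cycles, then $|\chi(v)|\le\chi(1)^{\alpha+o(1)}$. If $v$ has at most $k^{1-\alpha}$ fixed points, then $|\chi(v)|\le\chi(1)^{1-\alpha/2+o(1)}$. Here $\alpha$ is fixed, and $o(1)$ is uniform in $\chi$ and $v$ as $k\to\infty$ (Larsen, Shalev \cite{LaS}). Finally, $\sum_\chi\chi(1)^{-s}=2+O(k^{-s})$ for fixed $s>0$ (Liebeck, Shalev \cite{LiS}).

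\begin{lemma}\label{l:degrees}
Let $n/2\le n'\le2n$, and let $c'\in S_{n'}$ have at most $3n/T$ fixed points. Let $a,a'$ be compositions of $n'$ with $r,r'\le\rho$ parts. For uniform $v\in S_{n'}$, the expected number of numberings of the cycles of $v$ and $c'v$ that give the lengths $a,a'$ is
$$\frac{1+(-1)^{r-r'}\sgn c'+O(T^{-1/3})}{\prod a_i\prod a'_j}.$$
\end{lemma}

{\sc Proof.} By the Frobenius formula, the numerator is $\sum_\chi\chi(a)\chi(a')\chi(c')/\chi(1)$. The two linear characters give the main term. Any other term is at most $\chi(1)^{4\delta-50\delta+o(1)}\le\chi(1)^{-40\delta}$. \hfill$\square$

\sm

{\bf\punct Intersections of faces.}
We say that $u$ is {\it $\tau$-regular} if for any union $A$ of upper faces and any union $B$ of lower faces, of sizes $a$ and $b$,
\begin{equation}\label{eq:reg}
\bigl|\#(A\cap B)-ab/n\bigr|\le5\bigl(\sqrt{\tau ab/n}+\tau\bigr).
\end{equation}
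This implies $ab/2n-C\tau\le\#(A\cap B)\le2ab/n+C\tau$.

\begin{lemma}\label{l:reg}
A dessin fails to be $\tau$-regular with probability at most $n^7e^{-\tau}$.
\end{lemma}

{\sc Proof.} Fix $a$, $b$, and $k=\#(A\cap B)$. The conditions on $u$ are $uA=A$, $uB=c^{-1}B$. They are incompatible unless $\#(A\cap c^{-1}B)=k$. In that case their probability is the inverse of the number of pairs $(A,B)$ with the given $a,b,k$. So the expected number of pairs of unions of faces with these sizes equals the probability that $\#(A\cap c^{-1}B)=k$ for a uniform pair with these sizes.

Put the points independently into $A\cap B$, $A\setminus B$, $B\setminus A$, and the rest, with probabilities proportional to the prescribed sizes. We get precisely these sizes with probability at least $(n+1)^{-3}$. Now $\#(A\cap c^{-1}B)$ counts the $x\in A$ with $cx\in B$. Since $c$ has no fixed points, $I_n$ splits into three classes, in each of which the pairs $\{x,cx\}$ are disjoint. So we have a sum of three binomial variables with total mean $ab/n$. By the Bernstein inequality, it violates the bound \eqref{eq:reg} with probability at most $6e^{-\tau}$. It remains to sum over $a,b,k$. \hfill$\square$

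\sm

Apply \eqref{eq:reg} to a union of components $A=B$. For a $T$-regular dessin, $a\le2n/3$ implies $a\le CT$. Hence {\it all but $CT$ edges of a $T$-regular dessin lie in one component.}

\sm

{\bf\punct The number of faces.}

\begin{lemma}\label{l:wishart}
For integers $2\le z\le n$ we have $\E\,z^{[u]+[cu]}\le\exp(Cz\log n+Cz^{3/2})$.
\end{lemma}

{\sc Proof.} Let $G$ be a $z\times z$ matrix of independent standard complex Gaussian variables, and let $t_1\ge t_2\ge\dots$ be the eigenvalues of $GG^*$. Set $s=1-1/n$. By the Wick formula and the condition $k_j\ge2$,
$$
\E\,z^{[u]+[cu]}=\frac1{n!}\,\E\prod_j\operatorname{tr}(GG^*)^{k_j}\le\frac{\E\|t\|_2^n}{n!}\le C\,\E\,e^{s\|t\|_2}.
$$
For $\theta=256z$ we have $\|t\|_2\le t_1+\frac12\sum_{i\ge2,\,t_i>\theta}t_i+\theta\sqrt z$. The eigenvalues form a determinantal process with density $R(t)=e^{-t}\sum_{j<z}L_j(t)^2$, where $L_j$ are the Laguerre polynomials. By the Hadamard inequality its correlation functions are at most $\prod R(t_i)$. Therefore
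$$
\E\,e^{s\|t\|_2}\le e^{\theta\sqrt z}\int_0^\infty e^{st}R(t)\,dt\cdot\exp\int_\theta^\infty e^{t/2}R(t)\,dt.
$$
The bound $|L_j(t)|\le\sum_i\binom ji t^i/i!$ gives $|L_j(t)|\le(1+t)^j$ and $|L_j(t)|\le e^{2\sqrt{jt}}$. So the first integral is at most $n^{Cz}$, and the second is $O(1)$. \hfill$\square$

\section{The local limit theorem}

{\bf\punct The statement.}
Fix $\ell,\ell'$ as in Theorem \ref{th:kernel}. In this section $p=n/M$. We write $\ell_f$ for the perimeter prescribed to a face $f$, and set $F=r+r'$, $\lambda_f=p\ell_f$. Letters $i$ refer to upper faces and letters $j$ to lower faces, so $\sum\lambda_i=\sum\lambda_j=n$. Choose a longest upper face $i_0$ and a longest lower face $j_0$. Then $\lambda_{i_0},\lambda_{j_0}\ge n/\rho$.

The components of a numbered dessin determine a partition $\pi$ of the $F$ labels of faces. Let $\frz H_\pi$ be the number of numbered metric dessins with perimeters $\ell,\ell'$ and a given $\pi$. Let $m+1$ be the number of blocks of $\pi$, and let $v$ be the number of faces outside the block of $i_0$. The following statement contains Theorem \ref{th:kernel}.

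\begin{proposition}\label{pr:local}
{\rm a)} $H=H^*\bigl(1+O(T^{-1/3})\bigr)$.

{\rm b)} If $q<1/T$, then $\sum_{\pi:\,m\ge1}H_\pi=O(T^{-1/2})\,H^*$.

{\rm c)} If $q\ge1/T$ and $m\ge1$, then $H_\pi\le n^{-v/5}p^{-m}H^*$.
\end{proposition}

{\bf\punct The case $q<1/T$.\label{ss:small-q}}
Now $c$ has $M-n\le2n/T$ fixed points in $S_M$. By Lemma \ref{l:degrees} with $n'=M$, the count of all pairs $(\sigma,\sigma')$, transitive or not, is $H^*(1+O(T^{-1/3}))$. So for a) and b) it suffices to show that intransitive pairs contribute $O(T^{-1/2})H^*$.

An intransitive pair $(\sigma,c\sigma)$ has an invariant set $A$ of size $t\le M/2$. The expected number of such sets is
$$\theta_t\le\binom Mt^{-1}x^{-t}(1+x)^{M-n}(1+x^2)^{n/2}\qquad\text{for any }0<x\le1.$$
For $t>\sqrt n$ take $x=t/(M-t)$. Then $\binom Mtx^t\ge(1+x)^M/(M+1)$, and $\theta_t\le(M+1)e^{-t/8}$. This is enough, since $r!\,r'!\prod\ell_f=e^{o(T)}$.

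For $t\le\sqrt n$ take $x=tT/n$, which gives $\theta_t\le(e^3/T)^t$. Fix $A$ and the restriction of $\sigma$ to $A$. The cycles of $\sigma$ and $c\sigma$ in $A$ can be labeled in at most $\rho^{2t}$ ways, and the product of their lengths is at most $4^t$. We apply Lemma \ref{l:degrees} to the complement of $A$. The total relative contribution is at most $\sum_{t\ge1}(C\rho^2/T)^t=O(T^{-1/2})$.

\sm

{\bf\punct Short and long faces.}
In the rest of the section $q\ge1/T$. For a numbered dessin $u$, let $\Pi(u)$ be the probability that all perimeters are as prescribed. Set $\beta=\binom Mnp^nq^{M-n}$. By the Stirling formula, $\beta=(2\pi qn)^{-1/2}(1+O(T/n))$. We have
$$
\frac{\beta H}{\#\cC_M}=\E\num\mathbf 1_{\rm connected}\,\Pi(u),\qquad
\frac{\beta H^*}{\#\cC_M}=\Pi^*:=\frac{2\beta}p\prod_fw(\ell_f),
$$
and a similar formula for $H_\pi$. By \eqref{eq:w}, $\Pi^*\ge n^{-2F}p^{F-1}$. The number of numberings is $e^{o(T)}$. So, for dessins with $m+1$ components, terms of size $e^{-\kappa T}p^{F-1-m}$ affect neither a) nor c). We call them {\it negligible}.

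We say that a numbered dessin is {\it tame} if it is $T$-regular and
\begin{equation}\label{eq:window}
|a_f-\lambda_f|\le T\bigl(1+\sqrt{\lambda_f}\bigr)\qquad\text{for all }f.
\end{equation}
By Lemma \ref{l:reg} and \eqref{eq:bern}, the contribution of the other dessins is negligible.

A face is {\it short} if $\lambda_f\le T^{100}$, and {\it long} otherwise. An edge is {\it inner} if both its faces are long, and {\it outer} otherwise. In a tame dessin the total degree of the short faces is at most $T^{101}$. For long faces, let $\bar a_f$ be the number of inner edges of $f$, and let $m_{ij}$ be the number of common edges of $i$ and $j$. By \eqref{eq:reg} and \eqref{eq:window},
\begin{equation}\label{eq:mij}
a_f-\bar a_f=O\bigl(T^{-49}\sqrt{\lambda_f}\bigr),\qquad
m_{ij}=\frac{\lambda_i\lambda_j}n+O\bigl(T^{-49}\min(\lambda_i,\lambda_j)\bigr).
\end{equation}
In particular, $m_{ij_0}\ge\lambda_i/2\rho$ and $m_{i_0j}\ge\lambda_j/2\rho$. So all long faces lie in one component.

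\sm

{\bf\punct Perimeters of long faces.}
Consider the space $\R^d$ whose coordinates are indexed by the long faces other than $j_0$. Setting $\theta_{j_0}=0$, define
$$
Q(\theta)=\frac qn\sum_{i,j\ \rm long}\lambda_i\lambda_j(\theta_i+\theta_j)^2,\qquad
\|\theta\|^2=\sum_f\lambda_f|\theta_f|^2.
$$
For real $\theta$ we have
\begin{equation}\label{eq:Q}
T^{-2}\|\theta\|^2\le Q(\theta)\le2\|\theta\|^2.
\end{equation}
Indeed, the terms with $j=j_0$ or $i=i_0$ already give $Q\ge q\|\theta\|^2/5\rho^2$. Let $\gamma$ be the density of the centered Gaussian measure on $\R^d$ with covariance $Q$. Clearly, $\gamma\le1$.

\begin{lemma}\label{l:clt}
Let $u$ be tame. Fix lengths $y_x\le T/p$ of the outer edges such that the short faces have the prescribed perimeters. Then the long faces have the prescribed perimeters with probability
$$p^d\,\gamma(\lambda-a)\bigl(1+O(T^{-30})\bigr).$$
Moreover, $\gamma(\lambda-a)=\gamma(\lambda-\bar a)(1+O(T^{-30}))$.
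\end{lemma}

{\sc Proof.} The equation for $j_0$ follows from the others. For an inner edge $x$, let $v_x\in\{0,1\}^d$ be the indicator of its faces. The equations take the form $\sum\xi_xv_x=b$. By \eqref{eq:mij},
$$b_f=\lambda_f-a_f+O\bigl(T^{-48}\sqrt{\lambda_f}\bigr),\qquad\text{and so}\qquad\sum b_f^2/\lambda_f\le T^3.$$
By \eqref{eq:Q}, replacing $b$ by $\lambda-a$ or by $\lambda-\bar a$ changes $Q^{-1}(b)$ by $O(T^{-40})$. So it suffices to obtain the value $p^d\gamma(b)$.

Set $\psi(s)=\E e^{s\xi}$ and $\zeta_0=Q^{-1}b$, so $\|\zeta_0\|\le T^4$. By the Cauchy formula the probability is
$$
\Bigl(\frac p{2\pi}\Bigr)^d\int e^{-\langle\zeta,b\rangle}\prod_x\psi(\langle\zeta,v_x\rangle)\,d\theta,\qquad\zeta=\zeta_0+\sqrt{-1}\,\theta,
$$
where $\theta$ ranges over a fundamental domain of $(2\pi/p)\Z^d$. We take the domain $|\sigma_f|\le\pi/p$ in the unimodular coordinates $\sigma_i=\theta_i$, $\sigma_j=\theta_j+\theta_{i_0}$.

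Let $\|\theta\|\le T^4$. Then $|\langle\zeta,v_x\rangle|=O(T^{-46})$ and $\sum_x|\langle\zeta,v_x\rangle|^2=O(T^8)$. For small complex $s$ we have $\log\psi(s)=qs^2/2+O(|s|^3)$, uniformly in $p$. By \eqref{eq:mij}, $q\sum_x\langle\zeta,v_x\rangle^2=Q(\zeta)+O(T^{-40})$. So the integrand equals
$$\exp\bigl(-\tfrac12Q^{-1}(b)-\tfrac12Q(\theta)\bigr)\bigl(1+O(T^{-30})\bigr).$$
Outside this region $Q(\theta)\ge T^6$. Hence the region contributes $p^d\gamma(b)(1+O(T^{-30}))$.

Let $\|\theta\|>T^4$. Since $\|\theta\|^2\le C\rho\|\sigma\|^2$, there is an $f$ with $\lambda_f\sigma_f^2\ge T^7$. Divide the integrand by its value at $\theta=0$. Up to a phase, we get a product of characteristic functions of geometric variables with parameters $p_x\sim p$, $q_x\sim q$. Their absolute values are
$$\Bigl(1+\frac{4q_x}{p_x^2}\sin^2\frac{p\langle\theta,v_x\rangle}2\Bigr)^{-1/2}.$$
Keeping only the edges of $i_0$ and $j_0$, we bound the product by $\prod_f(1+\kappa q\sigma_f^2)^{-\lambda_f/4\rho}$. Its integral over our region is at most $e^{-T^5}$. The corresponding integral over the first region is at least $n^{-d}$. \hfill$\square$

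\sm

Let $\Pi_{\rm sh}(u)$ be the probability that the short faces have the prescribed perimeters. These conditions have rank $F-1-d-m$. By \eqref{eq:bern}, metrics with some $y_x>T/p$ give negligible terms both in $\Pi(u)$ and in $p^d\,\Pi_{\rm sh}(u)$. So for tame dessins
\begin{equation}\label{eq:factor}
\Pi(u)=\Pi_{\rm sh}(u)\,p^d\gamma(\lambda-a)\bigl(1+O(T^{-30})\bigr)+\text{negligible}.
\end{equation}

{\bf\punct Summation over degrees.}
For an integer $k$ with $|k-n|\le T^{101}$, we claim that
\begin{equation}\label{eq:sum}
\sum_{a\in\Z^d:\ \sum_ia_i=k}\gamma(\lambda-a)=\beta\bigl(1+O(T^{-1})\bigr).
\end{equation}
Indeed, all eigenvalues of $Q$ exceed $T^{98}$. By the Poisson summation formula, the sum equals the corresponding integral up to a factor $1+O(e^{-T})$, for any position of the center of $\gamma$. The integral is the density of the sum of the upper coordinates at a point $O(T^{101})$. This sum has variance $qn(1+O(T^{101}/n))$, which gives \eqref{eq:sum}.

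Shifting the center, we see that the lattice sum has the same exponential moments as the integral, up to the same factor. So $a_f-\lambda_f$ satisfies the Gaussian tail bound with mean $O(\sqrt{\lambda_f})$ and variance at most $\lambda_f$. The same holds for $a_{j_0}$, which is determined by the total degree of the lower faces. Hence \eqref{eq:sum} remains true under the restrictions \eqref{eq:window}.

Define a function of the degrees alone,
$$\Psi(a)=p^d\gamma(\lambda-a)\prod_{f\ \rm short}\P(Y_{a_f}=\ell_f)$$
if \eqref{eq:window} holds, and $\Psi(a)=0$ otherwise. Notice that $\Psi\le p^{F-1}$. By Lemma \ref{l:degrees},
\begin{equation}\label{eq:Psi}
\E\num\Psi(a)=\bigl(2+O(T^{-1/3})\bigr)\sum_a\frac{\Psi(a)}{\prod a_f}=\Pi^*\bigl(1+O(T^{-1/3})\bigr).
\end{equation}
Here we first sum over the long degrees by \eqref{eq:sum}, using $1/a_f=p^{-1}w(\ell_f)(1+O(T^{-49}))$ for the $d+1$ long faces. Then we sum over the short degrees by \eqref{eq:w}. The terms excluded by \eqref{eq:window} are negligible by \eqref{eq:bern}.

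\sm

{\bf\punct Short faces with common edges.}
An edge is {\it shared} if both its faces are short. Consider tame dessins with $s\ge1$ shared edges. Let $U$ be the set of faces that contain a shared edge, so $\#U\le2s$. Define $\Psi_U(a)$ by replacing the factors $\P(Y_{a_f}=\ell_f)$, $f\in U$, in $\Psi(a)$ by $p$. The equations for the faces in $U$ have rank $\#U-m$, and the other short faces have independent perimeters. Hence
\begin{equation}\label{eq:PsiU}
\Psi(a)\le\Psi_U(a),\qquad\Pi_{\rm sh}(u)\,p^d\gamma(\lambda-a)\le p^{-m}\Psi_U(a).
\end{equation}

\begin{lemma}\label{l:shared}
The contribution of tame dessins with $s\ge1$ shared edges to $\E\num\Psi_U(a)$ is at most $n^{-0.45s}\,\Pi^*$.
\end{lemma}

{\sc Proof.} {\sc Step 1.} Fix the short faces, that is, the set $O$ of outer edges and the restriction of $u$ to $O$. Then $u$ is a uniform bijection from $I=I_n\setminus O$ to $J=I_n\setminus u(O)$. Define bijections $\alpha,\alpha':J\to I$ as follows. To get $\alpha(z)$, start at $z$ and apply $u$ while the point is in $O$. To get $\alpha'(z)$, start at $cz$ and apply $cu$ in the same way. The canonical projections of $u$ and $cu$ to $I$ are $\bar u=\alpha u$ and $\bar c\,\bar u$, where $\bar c=\alpha'\alpha^{-1}$. The permutation $\bar u$ is uniform, and $\bar c$ coincides with $c$ outside at most $2\,\#O$ points.

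The cycles of $\bar u$ and $\bar c\,\bar u$ have lengths $\bar a_f$. By Lemmas \ref{l:degrees}, \ref{l:clt} and \eqref{eq:sum}, the conditional expectation of the sum of $p^d\gamma(\lambda-a)$ over tame numberings of the long faces is at most $C\beta p^{-1}\prod_{f\ \rm long}w(\ell_f)$.

{\sc Step 2.} Fix the degrees of the short faces. We claim that the expected number of collections of such faces with $s$ shared edges is at most
$$2\,T^{202s}\,n^{-s/2}\prod\nolimits_{f\ \rm short}a_f^{-1}.$$
Choose a starting edge in each face; this accounts for the product. The positions of the shared edges in the upper and lower faces can be chosen in at most $T^{202s}$ ways. We get $t\le T^{101}$ abstract edges, which must be labeled by elements of $I_n$. A labeling occurs with probability at most $(n-t)!/n!\le2n^{-t}$.

If a shared edge is followed by $z$ in its upper face and by $z'$ in its lower face, then $z'=cz$. These $s$ arrows $z\to z'$ form disjoint paths and cycles. The cycles have lengths $\ge2$, since $c$ has no fixed points. So there are at most $n^{t-s/2}$ labelings, which proves the claim.

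{\sc Step 3.} There are at most $T^s$ choices of $U$. The sum over the degree of a short face $f\notin U$ gives at most $w(\ell_f)$. For $f\in U$ it gives at most $p\sum_{a\le n}1/a\le T^{101}w(\ell_f)$. The total is at most $CT^{405s}n^{-s/2}\,\Pi^*$. \hfill$\square$

\sm

{\bf\punct End of the proof of Proposition \ref{pr:local}.}
A tame dessin with $s=0$ is connected, and its short faces have independent perimeters. For it the main term of \eqref{eq:factor} is $\Psi(a)$. Together with \eqref{eq:Psi}, \eqref{eq:PsiU}, and Lemma \ref{l:shared}, this gives
\begin{equation}\label{eq:L1}
\E\num\bigl|\mathbf 1_{\rm connected}\,\Pi(u)-\Psi(a)\bigr|=O(T^{-1})\,\Pi^*.
\end{equation}
Now a) follows from \eqref{eq:Psi}. In a tame dessin all edges outside the component of $i_0$ are shared, so $s\ge v/2$. Summing Lemma \ref{l:shared} over such $s$ and using \eqref{eq:factor}, \eqref{eq:PsiU}, we get c). \hfill$\square$

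\section{Square-tiled surfaces}

From now on $c$ is even, $p=n/N$, and $q=1-p$.

\sm

{\bf\punct Diagrams.\label{ss:diagrams}}
See \cite{KZ}, \cite{Zor}. A surface in $\cH$ has $n$ horizontal separatrices going to the right. Number them so that the counterclockwise rotation by $2\pi$ about the zeros is $c$. This can be done in $\frz$ ways, and automorphisms act on them freely. Let the edge $x$ be the saddle connection that starts along the separatrix $x$. Let $u(x)$ be the next edge on the boundary of the cylinder lying above $x$. Then the next edge on the boundary of the cylinder lying below $x$ is $cu(x)$. So each cylinder gives one upper face and one lower face.

A {\it diagram} $D$ is a numbered dessin with $r=r'$ for which the following directed graph is connected. Its vertices are the cylinders $1,\dots,r$, and an edge $x$ goes from the number of its lower face to the number of its upper face. The triangle inequality for the length $n-[\,\cdot\,]$ gives $2r\le n+[c]$, so $r\le3n/4$.

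A {\it triple} $(D,y,h)$ consists of a diagram, a metric with $\ell_i=\ell_i'$ for all $i$, and heights $h\in\N^r$. The conditions $\ell=\ell'$ say that $y$ is a circulation on the graph, and they have rank $r-1$. We set $M=\sum\ell_i$ and call $\sum h_i\ell_i$ the {\it area}. To recover a surface from a triple, we choose one of $\ell_i$ twists for each cylinder. Give a triple of area $N$ the weight
$$\mu(D,y,h)=\frac{\prod\ell_i}{2\,r!\,N(N-1)\cdots(N-n+1)}.$$
Then $\mu$ is the weighted number of surfaces divided by $2\,\#\cC_N$. Theorem \ref{th:count} states that the total mass of $\mu$ is $1+O(n^{-\delta})$.

\sm

{\bf\punct Removing the condition on the area.}
Give a triple of area at most $N$ the weight
$$W(D,y,h)=\frac p{n!\,r!}\prod_xpq^{y_x-1}\prod_i\ell_i\,q^{(h_i-1)\ell_i}.$$
For a set $\cE$ defined in terms of $D$ and $y$, we can sum over $h$. By \eqref{eq:w},
\begin{equation}\label{eq:W}
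W(\cE)\le\E\sum_{\rm pairings}p^{1-r}\prod_i(1+p\ell_i)\ \mathbf 1\{\ell=\ell',\ M\le N,\ \cE\}.
\end{equation}
The sum is over the bijections between upper and lower faces that give a connected graph. Since $pM\le n$, Lemma \ref{l:rank} gives the {\it trivial bound}: for a fixed $u$, the expectation of this sum over $y$ is at most $r!\,(2n/r)^r\le(2n)^r$.

\begin{lemma}\label{l:area}
Let $\cE$ be a set of triples of area $N$. Let $\cE'$ consist of the triples $(D,y',h)$ such that $y/2\le y'\le y$ for some $(D,y,h)\in\cE$. Then $\mu(\cE)\le n^CW(\cE')+n^{-n}$.
\end{lemma}

{\sc Proof.} Consider the triples with $L\le M<2L$, where $L$ is a power of 2. The circulation $y$ is a sum of at most $n$ positive multiples of simple directed cycles. So on some cycle all $y_x\ge L/n^2$. Set $\Delta=L/4n^4$. One of the intervals $(j\Delta,(j+1)\Delta]$ with $2n^2\le j\le2n^2+n$ contains no $y_x$. Take the lexicographically first simple directed cycle in the set $\{x:y_x>j\Delta\}$, and subtract an integer $t\in[0,\Delta]$ from the lengths of its edges.

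We get a triple from $\cE'$, and $\prod\ell_i$ decreases by a factor of at most 2. The set $\{x:y_x>j\Delta\}$ does not change. So the new triple and $j$ determine the cycle, and then the area determines $t$. Hence the sum of $\prod\ell_i/r!$ over our triples is at most $16n^5/L$ times the same sum over the triples in $\cE'$ with $M<2L$.

If $L\ge Nn^{-20}$, then $1/L\le n^{19}p$. Since $\binom Nnp^nq^{N-n}\ge\kappa/\sqrt n$, these $L$ contribute at most $n^CW(\cE')$.

Let $L<Nn^{-20}$. For a given $D$ there are at most $(2L)^{n-r+1}$ circulations, and $\sum_h\prod\ell_i\le N^r$. Also $\sum_D1/r!\le n!^2$ and $N!/(N-n)!\ge(N/e)^n$. Since $n-r\ge n/4$, the contribution to $\mu$ is at most $n^Ce^nn!^2(2L/N)^{n/4}$. The sum over these $L$ is less than $n^{-n}$. \hfill$\square$

\sm

{\bf\punct Surfaces with many cylinders.}

\begin{proposition}\label{pr:tail}
For $r>\rho$, the triples with $r$ cylinders have $\mu$-mass at most $\frac13n^{-\delta r/6}$.
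\end{proposition}

{\sc Proof.} By Lemma \ref{l:area}, it suffices to bound \eqref{eq:W} by $n^{-\delta r/5}$. Let $K=[u]+[cu]$. Apply Lemma \ref{l:wishart} with $z=\lceil r^{2/3}\rceil+1$, and use $\binom K{2b}\le z^K(z-1)^{-2b}$. We get
\begin{equation}\label{eq:moments}
\E\binom K{2b}\le C^r\,r^{-4b/3}\qquad\text{for all }b\ge0.
\end{equation}
For $r>n^{4/5}$ we take $b=r$ and use the trivial bound. The result is $(Cn^{-1/15})^r$.

Now let $r\le n^{4/5}$. Set $\tau=20r\log n=o(n)$ and $\eta=\delta/100$. By Lemma \ref{l: reg} and the trivial bound, we can assume that $u$ is $\tau$-regular.

\sm

{\sc Step 1. The root.} Take the $\lceil\eta r\rceil$ cylinders with the largest upper degrees and the $\lceil\eta r\rceil$ cylinders with the largest lower degrees. Their upper faces cover at least $\eta n$ edges, and so do their lower faces. By regularity, any union of upper faces meets any union of lower faces if both have at least $\eta n/3$ edges.

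Consider the graph induced on the chosen cylinders. In one of its components the upper faces cover at least $\eta n/3$ edges. Otherwise we could divide the components into two groups, each with this property; the lower faces of one group cover at least $\eta n/2$ edges, so the groups would be joined. The lower faces of the other components then cover less than $\eta n/3$ edges.

Call this component the {\it root}. It has $s\le3\eta r$ cylinders. Its upper faces and its lower faces each cover at least $\eta n/3$ edges. Hence at least $\eta^2n/20$ edges have both their faces in the root.

\sm

{\sc Step 2. Good and bad cylinders.} An edge of a face outside the root is {\it private} if its other face is in the root. Such a face is {\it poor} if less than the fraction $\eta/12$ of its edges are private. Applying regularity to the union of the poor upper faces and to the union of the poor lower faces, we see that their total degree is at most $C\tau$. A cylinder outside the root is {\it bad} if it has a poor face, and {\it good} otherwise. Let there be $b$ bad cylinders and $k$ good ones.

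Denote by $a_i$, $a'_i$ the upper and lower degrees of a cylinder. Set $t_x=1$ for edges of poor faces. For other edges set $t_x=1/a'_i$, where $i$ is the number of the lower face of $x$. Then $\sum t_x\le C\tau$. By Lemma \ref{l:rank} with $s_x=t_x/2$, for a large constant $C'$ the event $\{\ell=\ell',\ \sum t_xpy_x>C'\tau\}$ has probability at most $e^{-\tau}p^{r-1}$. We can discard it. For the remaining metrics, the inequality of arithmetic and geometric means gives
$$\prod_i(1+p\ell_i)\le(C\log n)^r\,(2n)^s\prod_{\rm good}a'_i.$$
For a good cylinder, $a'_i\le C\sum_{x,x'}1/a_i$, where $x$ and $x'$ range over the private edges of its upper and lower faces. We substitute this bound, and we order the good cylinders at the cost of a factor $1/k!$.

\sm

{\sc Step 3. Exploration.} To {\it reveal} an edge $x$ means to look at $u(x)$ and $y_x$. We reveal the faces of the bad cylinders, then those of the good cylinders one by one, and then the root. A private edge is unrevealed until the turn of its face. Until we reach the root, at least $\eta^2n/20$ edges are unrevealed. Of all properties of the three classes we keep only these two and the rank conditions stated below; this can only increase the sum.

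{\it Bad cylinders.} We choose $2b$ faces and pair them. The graph of the diagram is connected, so the $b$ equations $\ell_i=\ell'_i$ are independent. By \eqref{eq:moments}, the expected number of choices satisfying the equations is at most $C^rr^{-4b/3}\,b!\,p^b$. Given such a choice, the unrevealed part of $u$ is a uniform bijection, and the unrevealed lengths are independent.

{\it A good cylinder.} There are at most $n^2$ choices of unrevealed starting edges $x,x'$. We follow the upper face from $x$ and reveal edges when necessary. At each revealing, precisely one of the at least $\eta^2n/20$ free values of $u$ closes the face, namely the beginning of the known path through $x$. If this happens at the $t$-th revealing, then $a_i\ge t$. So the expectation of $1/a_i$ is at most $C\log n/n$.

Now $\ell_i$ is known, and we follow the lower face from $x'$. Let $S_t$ be the length of the known path through $x'$ before the $t$-th revealing, and let $y_t$ be the length revealed. Then $S_{t+1}\ge S_t+y_t$. For a geometric variable, $\P(y=j)=p\,\P(y\ge j)$. So the face closes with perimeter $\ell_i$ with probability at most
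$$\frac Cn\sum_t\P(S_t+y_t=\ell_i)=\frac{Cp}n\sum_t\P(S_t<\ell_i\le S_t+y_t)\le\frac{Cp}n,$$
because the last events are disjoint. Thus each good cylinder gives a factor $Cp\log n$, whatever was revealed before.

{\it The root.} There are at most $s!$ pairings of the remaining faces. The root is connected by unrevealed edges, so its equations hold with probability at most $p^{s-1}$.

\sm

The powers of $p$ cancel the factor $p^{1-r}$ in \eqref{eq:W}. We use $b!\le r^b$ and $1/k!\le e^rr^{-k}$, and sum over $b,k,s$. The result is at most
$$(C\log n)^{2r}\,n^{6\eta r}\,r^{-(1-3\eta)r/3}\le n^{-\delta r/4}.\eqno\square$$

{\bf\punct Estimates for the model.\label{ss:est-model}}
Let $r\le\rho$. Consider the measure $\nu_r$ on tuples $(a_i,\ell_i,h_i)_{2\le i\le r}$ with weights
$$\frac1{n\,(r-1)!}\prod_{i\ge2}\frac{\P(Y_{a_i}=\ell_i)}{a_i}\,(1-q^{\ell_i})\,q^{(h_i-1)\ell_i}.$$
Set $A=\sum a_i$, $B=p\sum h_i\ell_i$, and $E=p\sum(h_i-1)\ell_i$, with sums over $i\ge2$. The restriction of $\nu_r$ to $\{A<n\}$ is the part of the model of Subsect.~\ref{ss:model} with $r$ cycles.

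\begin{lemma}\label{l:model}
The sets $\{A<n\}$, $\{B<n\}$, and $\{B<n-4T,\ E\le2T\}$ differ by sets of $\nu_r$-measure $O(T^{-1})P_n(r)$. Also, $(r-1)!\,P_n(r)$ is nondecreasing for $r\le\rho$.
\end{lemma}

{\sc Proof.} Let $e_s(x)$ be the $s$-th elementary symmetric function of $1,\frac12,\dots,\frac1{x-1}$. Then $P_x(r)=e_{r-1}(x)/x$ and $\nu_r\{A<x\}=e_{r-1}(x)/n$. For $1\le s\le\rho$ and $x\ge n/2$,
$$s\,e_s(x)\ge e_{s-1}(x)\sum\nolimits_{s\le j<x}1/j\ge e_{s-1}(x).$$
This proves the second statement; in particular, $P_n(r)=e^{-o(T)}$. It also gives $e_s(x)\le e_s(x+1)\le(1+s/x)\,e_s(x)$. So the layer $|A-n|\le n^{2/3}$ has measure $O(rn^{-1/3})P_n(r)$.

Fix $(a_i)$ outside this layer. By \eqref{eq:bern}, the event $|p\sum\ell_i-A|\ge|A-n|/2$ has conditional probability at most $2\exp(-\kappa|A-n|^{1/2})$. A level set of $A$ has measure at most $(1+\log(A+1))^r$, so these events have total measure $O(e^{-T})$. Finally,
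\begin{equation}\label{eq:heights}
\sum\nolimits_h(1-q^\ell)\,q^{(h-1)\ell}\,e^{p(h-1)\ell/2}\le2,
\end{equation}
so the conditional probability of $E>2T$ is at most $2^re^{-T}$. \hfill$\square$

\sm

{\bf\punct Proof of Theorem \ref{th:count} and of Theorem \ref{th:cyl} for strata.\label{ss:end}}
By Proposition \ref{pr:tail}, it suffices to consider a fixed $r\le\rho$. Call a triple {\it exceptional} if $u$ is not $T$-regular, or some $py_x>2T$, or $p\sum(h_i-1)\ell_i>2T$. Apply Lemma \ref{l:area} and the trivial bound, together with Lemma \ref{l:reg}, \eqref{eq:bern}, and \eqref{eq:heights} respectively. We see that exceptional triples have mass at most $e^{-\kappa T}=O(T^{-1})P_n(r)$. So we assume $p(N-M)\le2T$.

We multiply $\mu$ by $r\ell_1/M$. By symmetry this does not change the induced measure on unordered lists. The triples with a connected dessin and given $(\ell,h)$ now have mass $X(\ell,h)\,H(\ell,\ell)/H^*(\ell,\ell)$, where
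$$
X(\ell,h)=\frac{\#\cC_M}{\#\cC_N}\cdot\frac{(1-q_M^{\ell_1})^2}{n\,(r-1)!}\prod_{i\ge2}\frac{(1-q_M^{\ell_i})^2}{\ell_i},\qquad q_M=1-\frac nM
$$
(we set $X=0$ for $M<n$). The function $1-(1-p)^\ell$ is concave in $p$, so $1-q_M^\ell=(1-q^\ell)(1+O(T/n))$. The ratio $\#\cC_M/\#\cC_N=\prod_{M<j\le N}(1-n/j)$ is at most $q^{N-M}$. For $q\ge1/T$ it equals $q^{N-M}(1+O(T^3/n))$. Therefore
\begin{equation}\label{eq:X}
X(\ell,h)\le\bigl(1+O(T^{-1})\bigr)\,(1-q^{\ell_1})^2q^{(h_1-1)\ell_1}\ \nu_r\bigl((\ell_i,h_i)_{i\ge2}\bigr),
\end{equation}
and equality holds if $q\ge1/T$ or $M=N$. Notice that for any integer $R\ge1$,
\begin{equation}\label{eq:div}
\sum_{h_1\ell_1=R}(1-q^{\ell_1})^2q^{(h_1-1)\ell_1}\le1+\sum_{h\ge2}(pR/h)^2e^{-pR/2}\le C.
\end{equation}

{\sc Connected dessins.} On the set $\{B<n-4T,\ E\le2T\}$ we have $ph_1\ell_1>4T$. This forces $h_1=1$, and the factor containing $\ell_1$ in \eqref{eq:X} is $1+O(e^{-T})$. By \eqref{eq:div} and Lemma \ref{l:model}, the rest of $\{B<n\}$ contributes $O(T^{-1})P_n(r)$. If $q<1/T$, the tuples with some $h_i>1$ have mass $O(r/T)P_n(r)$ in the model, and by \eqref{eq:X} also for $X$. Now Proposition \ref{pr:local}.a shows that the connected part of $\mu$ differs from the part of the model with $r$ cycles by $O(T^{-1/3})P_n(r)$ in total variation.

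\sm

{\sc Disconnected dessins.} The terms with $q_M<1/T$ contribute $O(T^{-1/2})P_n(r)$ by Proposition \ref{pr:local}.b. Consider the other terms. In a non-exceptional triple, all components except the largest have total length at most $CT^2/p$. So the largest component contains the longest face. Also, at the cost of a factor 2, we can assume that both faces of the cylinder 1 lie in it.

Fix the partition $\pi$ of faces, with $m$ small components containing $v$ faces. There are at most $(2r)^{2v}$ such partitions. In each small component the total upper and lower perimeters coincide. These $m$ equations for $\ell_2,\dots,\ell_r$ are independent, because the components are joined by cylinders into a connected graph. So $m$ of these circumferences are determined by the others.

We apply Proposition \ref{pr:local}.c and \eqref{eq:X}, and sum over $(\ell_1,h_1)$ by \eqref{eq:div}. Each determined cylinder, summed over its height, gives the factor $w(\ell_i)\le p$. These factors cancel $p^{-m}$. The contribution of $\pi$ is therefore at most
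$$Cn^{-v/5}\,\frac{(r-m-1)!}{(r-1)!}\ \nu_{r-m}\{B<n\}\le Cn^{-v/5}P_n(r),$$
by Lemma \ref{l:model}. The sum over $\pi$ is $O(T^{-1})P_n(r)$.

Summing over $r$, we get Theorem \ref{th:count} and the statements a)--c) of Theorem \ref{th:cyl} for the whole stratum. \hfill$\square$

\section{Connected components of strata}

{\bf\punct The classification.}
We recall the theorem of Kontsevich and Zorich \cite{KZ} for $g\ge4$. Hyperelliptic components occur only in $\cH(2g-2)$ and $\cH(g-1,g-1)$. If some $k_j$ is even, the rest of the stratum is connected. If all $k_j$ are odd, it has two components, which differ by the spin parity.

The parity is defined as follows, see \cite{John}, \cite{KZ}. For a surface $S$ there is a function $\Phi$ on $H_1(S;\Z/2)$ with $\Phi(x+x')=\Phi(x)+\Phi(x')+x\cdot x'$. On a simple closed curve that avoids the zeros, it equals the winding number plus 1. The parity is the sign of the nonzero sum $\sum_x(-1)^{\Phi(x)}$.

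Hyperelliptic components can be ignored. Indeed, number the incoming separatrices so that the edge $x$ ends along the separatrix $u(x)$. The hyperelliptic involution sends an outgoing separatrix $x$ to an incoming separatrix $\iota(x)$. The permutation $\iota$ commutes with $c$, so there are at most $n^2$ choices of it. Edges go to edges, which means $(\iota^{-1}u)^2=1$. Such $u$ have probability at most $C^n/\sqrt{n!}$. By Lemma \ref{l:area} and the trivial bound, for $r\le\rho$ they have mass $O(e^{-T})$.

It remains to treat the parity. Below all $k_j$ are odd. We regard $c$ as an element of $S_{n'}$, where $n\le n'\le2n$. Its fixed points correspond to marked regular points on the saddle connections.

\sm

{\bf\punct The parity of a diagram.}
Consider the real Clifford algebra with anticommuting generators $e_1,\dots,e_{n'}$, where $e_x^2=1$. We declare the increasing monomials orthonormal. For a cycle $f=(x_1\dots x_a)$, let $\omega_f$ be the odd part of $(1+e_{x_1})\cdots(1+e_{x_a})$. It does not depend on the starting point. For a permutation $u$ with numbered cycles $f_1,\dots,f_r$, set $\Omega(u)=\omega_{f_1}\cdots\omega_{f_r}$.

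\begin{lemma}\label{l:arf}
The parity of a surface with $r$ cylinders and numbered dessin $u$ is the sign of $(-1)^r\langle\Omega(u),\Omega(cu)\rangle$.
\end{lemma}

{\sc Proof.} We can sum $(-1)^\Phi$ over the homology of the surface punctured at the zeros and marked points. To a class we assign the set $X$ of edges that it crosses an odd number of times. This set determines the class modulo the cores of the cylinders. On a core $\Phi=1$. So the classes with a given $X$ cancel, unless $X$ has an odd number of edges in each face. In that case they all have the same $\Phi$. These $X$ are precisely the supports of the common monomials of $\Omega(u)$ and $\Omega(cu)$.

Represent such an $X$ by disjoint curves as follows. In each cylinder, join the first edges of $X$ in its two faces by a monotone arc. Join the remaining edges in consecutive pairs, by caps for the upper face and by cups for the lower face. In the two monomials, a cap or a cup gives a product of two generators, which commutes with the other factors. We can also permute the monotone arcs simultaneously in both monomials. So the inner product is a product over the curves.

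Let a curve cross the edges $z_1,\dots,z_t$, the first of them upward. Suppose that it runs through all its caps and cups from left to right. Then its winding number is 0. The two monomials are $e_{z_1}\cdots e_{z_t}$ and $e_{z_2}\cdots e_{z_t}e_{z_1}$, with inner product $(-1)^{t-1}$. Caps and cups alternate, so $t$ has the parity of the number $k$ of monotone arcs on the curve. Thus the inner product is $(-1)^{k+\Phi}$. Each cap or cup passed from right to left changes the sign of a monomial and changes the winding number by $\pm1$. So this formula holds for all curves. It remains to multiply over the curves. \hfill$\square$

\sm

{\bf\punct Projective characters.}
Let $\wt S\subset\mathrm{Pin}(n')$ be the double cover of the group of permutation matrices. Let $\wt A$ be its even part. Induction on $a$ shows that
$$\omega_f=e_{x_1}(1+e_{x_1}e_{x_2})\cdots(1+e_{x_{a-1}}e_{x_a}),$$
and that conjugation by $\omega_f$ sends $e_{x_i}$ to $e_{x_{i+1}}$ cyclically and changes the signs of the other generators. Hence
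$$\wt u=2^{-(n'-r)/2}\,\Omega(u)\,e_1\cdots e_{n'}$$
is a lift of $u$ to $\wt S$. Since $c$ has odd order, it has no eigenvalue $-1$, so its lifts have nonzero scalar parts. Let $\wt c$ be the lift with positive scalar part. For a numbered dessin with $r=r'$, define $\epsilon(u)=\pm1$ by
$$\wt{cu}=\epsilon(u)\,\wt c\;\wt u.$$
Then $\epsilon(u)$ is the sign of $\langle\Omega(u),\Omega(cu)\rangle$.

We need Schur's description of the irreducible representations of $\wt S$ in which $-1$ acts nontrivially; see \cite{HH}, Ch.~8, and \cite{Mac}, III.8. They are labeled by partitions $\lambda=(\lambda_1>\dots>\lambda_r)$ of $n'$. If $n'-r$ is odd, then $\lambda$ labels two representations with the same irreducible restriction to $\wt A$. Their characters vanish on all odd elements of types other than $\lambda$. If $n'-r$ is even, then $\lambda$ labels one representation, whose character vanishes on odd elements. It splits on $\wt A$ into two conjugate halves, and their characters coincide on all types other than $\lambda$. In both cases, for $c$ of odd order the character $\zeta^\lambda$ satisfies
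\begin{equation}\label{eq:schur}
\frac{|\zeta^\lambda(\wt c)|}{\zeta^\lambda(1)}=2^{-(n'-[c])/2}\,\frac{|X_\lambda(c)|}{X_\lambda(1)},\qquad
X_\lambda(1)=\frac{n'!}{\prod\lambda_i!}\prod_{i<j}\frac{\lambda_i-\lambda_j}{\lambda_i+\lambda_j}.
\end{equation}
Here $[c]$ is counted in $S_{n'}$, and $X_\lambda(c)$ is the coefficient of $x^\lambda$ in the product of the power sum $p_c(x_1,\dots,x_r)$ and the series $\prod_{i<j}(1-x_j/x_i)/(1+x_j/x_i)$.

\begin{lemma}\label{l:spin}
Let $a,a'$ be compositions of $n'$ with $r\le\rho$ parts each. The sum of $\epsilon(u)$ over the numbered dessins with degrees $a,a'$ has absolute value at most $2^{-n/4}\,n'!$.
\end{lemma}

{\sc Proof.} We work in the group algebra of $\wt S$, with the central element $-1$ identified with the number $-1$. Let $Z_a=\sum\wt u$ be the sum over permutations with numbered cycles of lengths $a$. Our sum is the coefficient of $\wt c$ in $Z_{a'}Z_a^*$, where $*$ inverts group elements.

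The element $Z_a$ is skew-symmetric in $a_1,\dots,a_r$. So it vanishes unless $a$ is a rearrangement of a strict partition $\lambda$. Conjugation by a lift of $\tau\in S_{n'}$ permutes the generators and multiplies each of them by $\sgn\tau$. The permutation multiplies $e_1\cdots e_{n'}$ by $\sgn\tau$. Hence
$$\wt\tau\,Z_a\,\wt\tau^{-1}=(\sgn\tau)^{n'-r+1}Z_a.$$

If $n'-r$ is odd, then $Z_a$ is central and is supported by odd elements of type $\lambda$. If $n'-r$ is even, then $Z_a$ is central for $\wt A$ and acts by opposite scalars in conjugate representations. In both cases Schur's theorem shows that $Z_a$ acts by zero in all representations with labels other than $\lambda$.

So $Z_{a'}Z_a^*$ is 0 or $\pm Z_aZ_a^*$. The last element is central and even, and it acts only in the representations with label $\lambda$. Its coefficients at even elements are therefore proportional to the complex conjugate of $\zeta^\lambda$. Its coefficient at 1 is $n'!/\prod a_i$.

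It remains to estimate \eqref{eq:schur}. On the torus $|x_i|=\lambda_i/n'$ we have $|p_c|\le1$, and each of the $r(r-1)/2$ fractions is at most $n'$. Also $n'!/\prod\lambda_i!\ge(n'+1)^{-r}\prod(n'/\lambda_i)^{\lambda_i}$. So the Cauchy estimate gives $|X_\lambda(c)|/X_\lambda(1)\le(n'+1)^{r^2}$. Finally, $n'-[c]=\sum(k_j-1)\ge2n/3$. \hfill$\square$

\sm

{\bf\punct End of the proof of Theorem \ref{th:cyl}.}
Fix $\ell$ with $r\le\rho$. Let $H^\pm$ be the parts of $H(\ell,\ell)$ that give surfaces of the two parities. By Lemma \ref{l:arf}, they do not depend on the heights and twists. We claim that
$$H^+-H^-=O(T^{-1/3})\,H^*(\ell,\ell).$$

Let $q_M\ge1/T$. Take $n'=n$. By Lemma \ref{l:arf} and \eqref{eq:L1}, it suffices to estimate $\E\num\epsilon(u)\Psi(a)$. By Lemma \ref{l:spin} and \eqref{eq:Psi}, its absolute value is at most
$$2^{-n/4}\sum\nolimits_a\Psi(a)\le2^{-n/4}\,n^{2r}\,\Pi^*.$$

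Let $q_M<1/T$. Take $n'=M$ and mark all integer points of the saddle connections, so that degrees coincide with perimeters. By Lemma \ref{l:spin}, the signed count of all pairs is at most $2^{-n/4}\,\#\cC_M\le2^{-n/4}M^{2r}H^*$ in absolute value. The intransitive pairs were estimated in Subsect.~\ref{ss:small-q}. This proves the claim.

Thus $H^\pm=\frac12H^*(1+O(T^{-1/3}))$ for each $\ell$. The estimates of Subsect.~\ref{ss:end} now apply to each parity separately, with the factor $1/2$ in the main term. This gives d), and also a)--c) for each non-hyperelliptic component. \hfill$\square$

\end{document}
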